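# A linear polarity bound for weak Jacobi forms and a pole gap for mock theta functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheng, Duncan and Harvey showed that extremal Jacobi forms, whose mock modular forms have polarity 1, exist for only six indices. We treat arbitrary polarity. Every non-zero weak Jacobi form of weight 0 and index $m-1$ has polarity greater than $m/250$. This order of magnitude is best possible, and we find the asymptotic dimension of the space of forms of bounded polarity. The method also shows that every mock theta function of any level, other than a holomorphic modular form, has a pole of order greater than $1/1200$ at some cusp.

## 1. Introduction

Write $\tau=x+iy$, $e(u)=e^{2\pi iu}$, $q=e(\tau)$, $\zeta=e(z)$, and
$$\theta_{m,r}=\sum_{d\equiv r\,(2m)}q^{d^2/4m}\zeta^d,\qquad S_{m,r}=\sum_{d\equiv r\,(2m)}d\,q^{d^2/4m}.$$
For $m\ge2$ let $J_{0,m-1}$ be the space of weak Jacobi forms of weight 0 and index $m-1$. Put $\Psi_{1,1}=-i\eta^3\theta_1(\tau,2z)/\theta_1(\tau,z)^2$. By [CDH, §§2.3–2.4], each $\phi\in J_{0,m-1}$ has a decomposition
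$$\Psi_{1,1}\phi=\chi\sum_{k\in\mathbb Z}q^{mk^2}\zeta^{2mk}\frac{q^k\zeta+1}{q^k\zeta-1}+\sum_{0<r<m}h_r\,(\theta_{m,-r}-\theta_{m,r}),\qquad h_r=\sum_{n\ge0}c(n,r)\,q^{n-r^2/4m}.\tag{1}$$
Here $\chi=\phi(\tau,0)$ is a constant, and $h=(h_r)$ is a mock modular form of weight $1/2$ with shadow $\chi(S_{m,r})$. Up to sign, the $c(n,r)$ are the multiplicities in the $N=4$ character decomposition of $\phi$.

Call $r^2-4mn$ the *polarity* of the term $(n,r)$, and set
$$J(m,D)=\{\phi\in J_{0,m-1}: c(n,r)=0\text{ whenever }r^2-4mn>D\}.$$

### Previous results

- A form $\phi$ is *extremal* if $(0,1)$ is the only term of non-negative polarity that can occur. In particular, extremal forms lie in $J(m,1)$. The main theorem of Cheng, Duncan and Harvey [CDH, Theorem 2.2] says that they span a line if $m-1$ divides 12, and vanish otherwise.
- Dabholkar, Murthy and Zagier [DMZ] showed that no non-zero weak Jacobi form of weight 1 has all polarities at most 1.
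- The strongest result I know is due to Cheng and Duncan [CD, Theorem 1.2.1]. They consider *mock Jacobi theta functions*: weight 1 mock Jacobi forms with any shadow of theta type. Those with all polarities at most 1 span a 34-dimensional space, and the largest index that occurs is 78.

All three results concern polarity 1, and both classifications rest on the non-vanishing of central $L$-values. For general $D$ I know of no earlier bound on $m$. The nearest analogue is VanderKam's theorem [Va] that the first $d$ Hecke translates of the winding element on $X_0(p)$ are independent for $p\gg d^{2+\varepsilon}$. It corresponds to prime index and square polarities.

### New results

**Theorem 1.**

(a) *For all $m\ge2$ and $D\le m/250$, we have $J(m,D)=0$.*

(b) *For $\varepsilon>0$, $m\ge m_0(\varepsilon)$ and $D\ge m/6+m^{1/2+\varepsilon}$, we have $J(m,D)\neq0$.*

(c) *As $m\to\infty$, uniformly for $0\le D<4m$,*
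$$\dim J(m,D)=\tfrac14\max\left(0,\;D-\tfrac m6\right)+o(m).$$

So for every $D$ only finitely many indices occur, and the largest $m$ lies between $(6-o(1))D$ and $250D$. Part (b) is a parameter count of the kind used in [GGKMO] and [DMZ]. It is included to show that (a) has the right order.

The lower bound extends to all theta shadows and all levels. Put $\xi H=2iy^{1/2}\,\overline{\partial_{\bar\tau}H}$, and let $\Theta$ be the span of all the $S_{m,r}$, for all $m$ and $r$. A *completed mock theta function* (cf. [Za]) is a smooth function $H$ on the upper half-plane $\mathbb H$ such that:

- $H$ transforms like $\sum_n q^{n^2}$ under some $\Gamma(N)$ with $4\mid N$;
- $H$ grows at most exponentially at the cusps;
- $\xi H\in\Theta$.

Its *pole order* $P(H)$ is the least $P\ge0$ such that $H|_{1/2}\gamma=O(e^{2\pi Py})$ as $y\to\infty$, for all $\gamma\in\mathrm{Mp}_2(\mathbb Z)$. Thus poles are measured in powers of $q$ at every cusp.

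**Theorem 2.** *Let $H$ be a completed mock theta function that is not a holomorphic modular form. Then $P(H)>1/1200$. If $\xi H=0$, then $P(H)>1/1000$. There is an example with $\xi H=0$ and $P(H)=1/360$.*

**Corollary 3.** *Every non-zero mock Jacobi theta function of weight 1 and index $m$ has a term of polarity greater than $m/300$.*

This extends the finiteness in [CD] to every bound on the polarity. For $D=1$, the exact lists in [CDH] and [CD] are more precise than our bounds, and we do not reprove them.

**Corollary 4.** *No strongly rational vertex operator algebra has effective central charge in the interval $(1,\,1.024]$.*

As I recall it, the question of such a gap above $c=1$ goes back to Benjamin and Lin [BL].

The idea of the proof is as follows. A form with a very small pole can be cut off high in the cusp at little cost. The result is nearly holomorphic but far from every holomorphic modular form, which contradicts the spectral gap in weight $1/2$. A shadow adds to the cost, and a sieve estimate controls this extra cost for theta series. We use neither non-vanishing theorems for $L$-values nor tables of newforms.

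## 2. Notation and quoted results

Let $\Gamma=\mathrm{Mp}_2(\mathbb Z)$, and let $\mathcal F$ be the standard fundamental domain. A *congruence representation* is a finite-dimensional unitary representation $\rho$ of $\Gamma$ that is trivial on the lift of some $\Gamma(N)$, $4\mid N$, given by the theta multiplier. For $F$ of weight $k$ for $\rho$, put
$$\|F\|^2=\int_{\mathcal F}|F|^2y^{k-2}\,dx\,dy.$$
If $F$ has weight $1/2$ for $\rho$, then $\xi F$ has weight $3/2$ for $\bar\rho$. Since $F$ has period $N$ and $|F|$ has period 1, Parseval's identity applies to $\int_0^1|F|^2dx$.

Let $V_m=\mathbb C[\mathbb Z/2m]$, with orthonormal basis $e_d$. Let $\rho_m$ be the Weil representation on $V_m$, which is a congruence representation. The form $S_m=\sum_r S_{m,r}e_r$ has weight $3/2$ for $\rho_m$. Its values span the odd subspace $V_m^-$, because the $S_{m,r}$ with $0<r<m$ have distinct leading exponents.

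**(A) The spectral gap.** Put $\nu=7/128$. Consider the Maass Laplacian of weight $1/2$ on $\Gamma_0(4N)$, with the theta multiplier twisted by a Dirichlet character. *Its $L^2$-spectrum lies in $\{3/16\}\cup[1/4-\nu^2,\infty)$, and the eigenvalue $3/16$ comes only from holomorphic modular forms.*

Indeed, the continuous spectrum starts at $1/4$, and the residual spectrum consists of theta series. The Shimura correspondence doubles the spectral parameter of the remaining cusp forms, so the Kim–Sarnak bound $7/64$ applies. See [Wa], [Sa2], [KS] and [TT, §3].

The same statement holds for $\Gamma(N)$: enlarge $N$ to a square, substitute $\tau\mapsto N\tau$, and decompose forms on $\Gamma_1(N^2)$ by characters. The quadratic form of the Laplacian minus $3/16$, evaluated at $y^{1/4}F$, is $\|\xi F\|^2$.

Hence, if $F$ is locally Lipschitz of weight $1/2$ for a congruence representation, and $\|F\|$ and $\|\xi F\|$ are finite, then
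$$\|\xi F\|^2\ge\lambda\,\|F-F_0\|^2,\qquad\lambda=\tfrac1{16}-\nu^2,\tag{2}$$
where $F_0$ is the orthogonal projection of $F$ to the holomorphic modular forms. Such an $F$ lies in the form domain because the surface is complete.

**(B) Skoruppa's theorems** [Sk]. *There is no non-zero holomorphic Jacobi form of weight 1 for $\mathrm{SL}_2(\mathbb Z)$.*

We also need his decomposition of $\rho_m$. For $m=m_0t^2$ there is an equivariant isometry
$$U_t:V_{m_0}\to V_m,\qquad U_te_r=t^{-1/2}\sum_{\substack{s\bmod 2m_0t\\ s\equiv r\,(2m_0)}}e_{ts}.$$
Let $V_m^{\rm new}$ be the orthogonal complement of the images of the $U_t$ with $t>1$. For a prime $p\mid m$, let $A_p$ act by negation on the $p$-primary part of $\mathbb Z/2m$. Let $V_m^{{\rm new},\alpha}$ be the joint eigenspace of the $A_p$ in $V_m^{\rm new}$ with signs $\alpha=(\alpha_p)$. *Then $V_m$ is the orthogonal sum of the spaces $U_tV_{m/t^2}^{{\rm new},\alpha}$, and these are irreducible and pairwise inequivalent* [Sk, Satz 1.8].

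**(C) Equidistribution of horocycles** [Sa1]. *If $\Phi$ is bounded and continuous on $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$, then $\int_0^1\Phi(x+iy)\,dx\to\frac3\pi\int_{\mathcal F}\Phi\,y^{-2}dx\,dy$ as $y\to0$.*

## 3. A criterion excluding small poles

**Lemma 5.** *Let $M\in\{250,300\}$ and $0<n\le1/(4M)$. There is a compactly supported Lipschitz function $\psi_n:[1,\infty)\to\mathbb R$ with $\psi_n(1)=1$ such that*
$$\Lambda_n:=\int_1^\infty\left(\lambda\psi_n^2-y^2\psi_n'^2\right)y^{-3/2}e^{4\pi ny}\,dy$$
*exceeds $0.018$ if $M=300$, and exceeds $0.008$ if $M=250$.*

*Proof.* Put $L=\log M$, $w(s)=s-1+e^{-s}$ and $W(u)=w(L-u)/w(L)$. Then $W(0)=1$ and $W(L)=0$. Define
$$\psi_n(y)=y^{1/4}e^{-2\pi n(y-1)}W(\log y)\qquad(1\le y\le M),$$
and $\psi_n(y)=0$ for $y>M$. Substitute $u=\log y$ and write $t=4\pi ne^u$. Integrating the cross term by parts gives
$$\begin{aligned}e^{-4\pi n}\Lambda_n&=\int_0^L\Big(\lambda W^2-\big(W'+(\tfrac14-\tfrac t2)W\big)^2\Big)du\\&=\tfrac14-2\pi n-\int_0^L\Big(W'^2+\big(\nu^2+\tfrac t4+\tfrac{t^2}4\big)W^2\Big)du.\end{aligned}$$
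With $s=L-u$ we have $t\le\pi e^{-s}$. Direct integration gives
$$\int_0^Lw'^2ds\le L-\tfrac32+\tfrac2M,\qquad \int_0^Lw^2ds\le\tfrac{(L-1)^3}3+\tfrac56,$$
$$\int_0^Le^{-s}w^2ds\le\tfrac56-\tfrac{L^2+1}M,\qquad\int_0^Le^{-2s}w^2ds\le\tfrac1{18}.$$
For the last two bounds, the integrals over $[0,\infty)$ equal $5/6$ and $1/18$, and $w(s)\ge s-1>0$ for $s\ge L$. Therefore
$$e^{-4\pi n}\Lambda_n\ge\frac14-\frac\pi{2M}-\frac E{w(L)^2},\tag{3}$$
where
$$E=L-\frac32+\frac2M+\nu^2\Big(\frac{(L-1)^3}3+\frac56\Big)+\frac\pi4\Big(\frac56-\frac{L^2+1}M\Big)+\frac{\pi^2}{72}.$$
The values are as follows.

| $M$ | $E$ | $w(L)^2$ | $\pi/(2M)$ | right side of (3) |
|---|---|---|---|---|
| 300 | $<5.021$ | $>22.156$ | $<0.00524$ | $>0.018$ |
| 250 | $<4.817$ | $>20.479$ | $<0.00629$ | $>0.008$ |

Since $e^{4\pi n}>1$, the lemma follows. ∎

For a vector-valued cusp form $g=\sum_{n>0}g_nq^n$ of weight $3/2$, define
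$$B_\delta(g)=\sum_{0<n\le\delta}\frac{|g_n|^2}{2\sqrt n}.$$

**Proposition 6.** *Let $(M,\kappa)$ be $(300,2/9)$ or $(250,1/10)$, and put $\delta=1/(4M)$. Let $H$ be smooth of weight $1/2$ for a congruence representation, with $H=O(e^{2\pi\delta y})$ as $y\to\infty$. Suppose that $g=\xi H$ is a holomorphic cusp form with $B_\delta(g)\le\kappa\|g\|^2$. Then $H$ is a holomorphic modular form.*

*Proof.* For a real function $f(y)$ and a constant vector $v$,
$$\xi\big(f(y)\,v\,q^{-n}\big)=y^{1/2}f'(y)\,\bar v\,\overline{q^{-n}}.\tag{4}$$
Define $b_n$ by $g_n=-2\sqrt n\,\overline{b_n}$. By (4) and the growth hypothesis,
$$H=\sum_{n\ge-\delta}a_nq^n+\sum_{n>0}b_n\operatorname{erfc}\big(\sqrt{4\pi ny}\big)q^{-n},$$
with $n$ running through $\frac1N\mathbb Z$. Let $I=\frac1N\mathbb Z\cap(0,\delta]$. For $n\in I$ put
$$u_n(y)=a_{-n}+b_n\operatorname{erfc}\big(\sqrt{4\pi ny}\big),\qquad v_n=u_n(1).$$
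Write $\Sigma=\sum_{n\in I}|v_n|^2$ and $B=B_\delta(g)=\sum_{n\in I}2\sqrt n\,|b_n|^2$.

*Step 1: the cost of the shadow.* Let a dot denote the bilinear dot product. The differential $(H\cdot g)\,d\tau$ is $\Gamma$-invariant, and its exterior derivative is $-|g|^2y^{-1/2}dx\wedge dy$. Stokes' theorem on $\mathcal F$ gives the Bruinier–Funke identity [BF, Proposition 3.5]:
$$\|g\|^2=\sum_{n\in I}a_{-n}\cdot g_n=-\sum_{n\in I}2\sqrt n\,\langle a_{-n},b_n\rangle.$$
In the region $y>1$, the mode $g_nq^n$ contributes $2\sqrt n\,|b_n|^2\operatorname{erfc}(\sqrt{4\pi n})$ to $\|g\|^2$. Removing these contributions for $n\in I$ leaves
$$G:=\|g\|^2-\sum_{n\in I}2\sqrt n\,|b_n|^2\operatorname{erfc}\big(\sqrt{4\pi n}\big)=-\sum_{n\in I}2\sqrt n\,\langle v_n,b_n\rangle.$$
The first expression and the hypothesis give
$$G\ge(1-\kappa)\|g\|^2\ge\frac{1-\kappa}\kappa B.\tag{5}$$
The second expression and Cauchy–Schwarz give $G^2\le2\sqrt\delta\,\Sigma B$. Hence
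$$G\le\frac{\kappa}{(1-\kappa)\sqrt M}\,\Sigma.\tag{6}$$
The constant in (6) is less than $0.0165$ for $M=300$, and less than $0.0071$ for $M=250$.

*Step 2: cutting off the poles.* For $y\ge1$ define
$$F=H+\sum_{n\in I}\big(\psi_n(y)v_n-u_n(y)\big)q^{-n}.$$
The correction vanishes at $y=1$. It is equivariant under the stabiliser of $\infty$, because each Fourier mode of $H$ is. The distinct translates of the horoball $\{y>1\}$ are disjoint. So we may extend $F$ equivariantly to these translates, and put $F=H$ elsewhere.

The resulting $F$ has weight $1/2$, is locally Lipschitz, and is bounded on $\mathcal F$. In particular $\|F\|<\infty$. By (4) and Parseval,
$$\|\xi F\|^2=G+\sum_{n\in I}|v_n|^2\int_1^\infty\psi_n'^2\,y^{1/2}e^{4\pi ny}dy.$$
The holomorphic modular form $F_0$ has no negative Fourier modes, so
$$\|F-F_0\|^2\ge\sum_{n\in I}|v_n|^2\int_1^\infty\psi_n^2\,y^{-3/2}e^{4\pi ny}dy.$$
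Now (2) gives $G\ge\sum_{n\in I}\Lambda_n|v_n|^2$.

By Lemma 5, this contradicts (6) unless $\Sigma=0$. So $\Sigma=0$ and $G=0$, and (5) gives $g=0$. Then every $b_n$ vanishes, and $a_{-n}=v_n=0$ for $n\in I$. ∎

## 4. Theta series satisfy the criterion

**Proposition 7.** *Let $g$ have weight $3/2$ for a congruence representation, with all components in $\Theta$. Then*
$$B_{1/1200}(g)\le\tfrac29\|g\|^2.$$
*If $g$ is a multiple of $S_m$, then also $B_{1/1000}(g)\le\frac1{10}\|g\|^2$.*

*Proof.* *Step 1: reduction to one index.* For squarefree $\ell$, let $\Theta_\ell$ be the span of all the $S_{\ell k^2,r}$. It is $\Gamma$-stable, and its exponents lie in $\ell\,\mathbb Q^{\times2}$. So $\Theta=\bigoplus_\ell\Theta_\ell$, and the $\Theta_\ell$-part of $g$ is modular for the same representation as $g$.

The quantity $B_\delta$ is additive over these parts. So is $\|\cdot\|^2$, by Parseval and (C) applied to $y^{3/2}|g|^2$. We may therefore assume that only one $\ell$ occurs.

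We have $S_{m,r}=k^{-1}\sum_sS_{mk^2,ks}$, summed over $s\bmod 2mk$ with $s\equiv r\pmod{2m}$. So for a suitable $m$ we can write
$$g=\tfrac12\Omega S_m=\sum_{d\ge1}d\,q^{d^2/4m}\,\Omega e_d,$$
where $\Omega$ is a linear map on $V_m$ that kills the even vectors. Since the values of $S_m$ span $V_m^-$, the map $\Omega$ is equivariant.

Let $f(d)=|\Omega e_d|^2$. This is a periodic function; denote its mean by $\bar f$. By (C),
$$\|g\|^2=\frac\pi3\lim_{y\to0}y^{3/2}\sum_{d\ge1}d^2f(d)e^{-\pi d^2y/m}=\frac{m^{3/2}\bar f}{12}.$$
Hence, for $g\ne0$ and $\delta=1/(4M)$,
$$\frac{B_\delta(g)}{\|g\|^2}=R(f):=\frac{12}{m\bar f}\sum_{1\le d\le X}d\,f(d),\qquad X=\sqrt{m/M}.\tag{7}$$
We will use the bound $\sum_{1\le d\le Z}d\le Z^2$, valid for all $Z\ge0$.

If $g$ is a multiple of $S_m$, then $f$ vanishes on multiples of $m$ and is constant elsewhere. Take $M=250$. Then $R(f)=0$ for $m<250$, and otherwise $R(f)\le12X^2/(m-1)\le12/249<1/10$. This proves the second assertion. From now on $M=300$.

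*Step 2: reduction to a new irreducible component.* We have $f(d)=\langle\Omega^*\Omega e_d,e_d\rangle$. By (B) and Schur's lemma, $\Omega^*\Omega$ is a non-negative combination of the orthogonal projections $\Pi$ onto the irreducible components of $V_m$. So it suffices to bound $R(f)$ when $f(d)=\langle\Pi e_d,e_d\rangle$.

Suppose that $\Pi=U_t\Pi_0U_t^*$, and let $f_0$ be the function attached to $\Pi_0$. Then $f(d)=t^{-1}f_0(d/t)$ for $t\mid d$, and $f(d)=0$ otherwise. Thus $R(f)$ equals $R(f_0)$, computed at index $m/t^2$. We may therefore assume that
$$\Pi=\prod_{p\mid m}\frac{1+\alpha_pA_p}2\prod_{p^2\mid m}(1-U_pU_p^*).$$
Here
$$U_pU_p^*e_d=\frac{\mathbf 1_{p\mid d}}p\sum_{j\bmod p}e_{d+2mj/p}.$$
The operators indexed by $p$ act only on the $p$-primary tensor factor of $V_m$. So $f$ is a constant multiple of $\prod_{p\mid m}f_p$, where for $p^k\,\|\,m$
$$f_p(d)=\begin{cases}1+\alpha_p\mathbf 1_{p\mid d},&k=1,\\[2pt]1-\frac1p\mathbf 1_{p\mid d}+\alpha_p\big(\mathbf 1_{p^k\mid d}-\frac1p\mathbf 1_{p^{k-1}\mid d}\big),&k\ge2.\end{cases}$$
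In these two cases the mean of $f_p$ is $1+\alpha_p/p$ and $1-p^{-2}$ respectively. The sum of the absolute values of its coefficients is at most $2$ and $2+2/p$ respectively. In both cases this sum is at most $2p/(p-1)$ times the mean.

Let $\omega$ be the number of distinct prime factors of $m$, and let $\varphi$ be Euler's function. We conclude that
$$f(d)=\sum_{j\mid m}\beta_j\mathbf 1_{j\mid d},\qquad\sum_j\frac{\beta_j}j=\bar f,\qquad\sum_j|\beta_j|\le\frac{2^\omega m}{\varphi(m)}\bar f.\tag{8}$$

*Step 3: the case $\omega\le7$.* The function $f$ is non-negative and depends only on $\gcd(d,m)$. For $j\mid m$, the integers with $\gcd(d,m)=j$ have density $\varphi(m/j)/m\ge\varphi(m)/(jm)$. Those in $[1,X]$ have sum at most $X^2/j$. Hence
$$\sum_{d\le X}d\,f(d)\le X^2\sum_{j\mid m}\frac{f(j)}j\le X^2\frac m{\varphi(m)}\bar f.$$
For $\omega\le7$, the ratio $m/\varphi(m)$ is largest at $m=2\cdot3\cdots17=510510$. Therefore
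$$R(f)\le\frac1{25}\cdot\frac{510510}{92160}<0.2216<\frac29.$$

*Step 4: the case $\omega\ge8$.* For every $j\ge1$, the sum of the multiples of $j$ in $[1,X]$ differs from $X^2/(2j)$ by at most $X/2$. By (8),
$$R(f)\le\frac{12}m\Big(\frac{X^2}2+\frac X2\cdot\frac{2^\omega m}{\varphi(m)}\Big)\le\frac1{50}+\frac6{\sqrt{300}}\prod_{p\mid m}\frac{2\sqrt p}{p-1}.$$
The factors $2\sqrt p/(p-1)$ decrease with $p$, and are less than 1 for $p\ge7$. So the product is at most its value for the first eight primes, which is
$$\frac{256\sqrt{9699690}}{1658880}<\frac12.$$
Thus $R(f)<0.02+0.174<2/9$. ∎

## 5. The lower bounds

**Proof of Theorem 1(a).** Let $\phi\in J(m,D)$ with $D\le m/250$. Extend $h$ to a $V_m^-$-valued function by $h_{-r}=-h_r$. By [CDH, §2.3], its completion $H$ has weight $1/2$ for $\bar\rho_m$, and $\xi H=c_m\bar\chi S_m$ with $c_m\ne0$.

Since $D/(4m)\le1/1000$, Propositions 6 and 7 apply with $M=250$. They show that $H$ is a holomorphic modular form. So $\chi=0$, and by (1) the function $\Psi_{1,1}\phi$ is a holomorphic Jacobi form of weight 1. It vanishes by (B). ∎

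**Proof of Theorem 2.** Form the vector $(H|\gamma)_\gamma$, where $\gamma$ runs through $\Gamma$ modulo the lift of $\Gamma(N)$, a normal subgroup. This vector has weight $1/2$ for a congruence permutation representation. The components of its image under $\xi$ lie in $\Theta$, because $\Theta$ is $\Gamma$-stable.

If $P(H)\le1/1200$, Propositions 6 and 7 with $M=300$ show that $H$ is a holomorphic modular form. If $\xi H=0$ and $P(H)\le1/1000$, Proposition 6 with $M=250$ gives the same conclusion.

For the example, let $k$ and $a$ be odd with $0<a<k$, and put
$$\vartheta_{k,a}=\sum_{n\in\mathbb Z}(-1)^nq^{(2kn+a)^2/8k}=q^{a^2/8k}+\cdots.$$
For fixed $k$ these functions span a $\Gamma$-stable space: they are $\eta$ times the characters of the $(2,k)$ minimal model. Take $H=\vartheta_{5,1}\vartheta_{9,1}/\eta$. Every $H|\gamma$ is a combination of the functions $\vartheta_{5,a}\vartheta_{9,b}/\eta$. The least exponent among these is
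$$\frac1{40}+\frac1{72}-\frac1{24}=-\frac1{360},$$
and $H$ attains it. ∎

**Proof of Corollary 3.** In [CD], a shadow has theta type if its exponents are all of the form $d^2/4m$. By a theorem of Vignéras [Vi], a congruence cusp form of weight $3/2$ supported on finitely many square classes lies in $\Theta$. So the completed theta-coefficients of a mock Jacobi theta function are completed mock theta functions.

If all polarities are at most $m/300$, their pole orders are at most $1/1200$. By Theorem 2 the form is then a holomorphic Jacobi form of weight 1, and it vanishes by (B). ∎

**Proof of Corollary 4.** The characters of the irreducible modules are holomorphic on $\mathbb H$ and span an $\mathrm{SL}_2(\mathbb Z)$-stable space [Zh]. They are invariant under a congruence subgroup [DLN]. By the definition of the effective central charge $\tilde c$, their least exponent is $-\tilde c/24$.

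Suppose that $\tilde c>1$, and let $H$ be $\eta$ times a character attaining this exponent. Then $\xi H=0$ and $P(H)=(\tilde c-1)/24>0$. Theorem 2 gives $\tilde c>1+24/1000$. ∎

## 6. The dimension of $J(m,D)$

**Proof of Theorem 1(b).** By [EZ, Theorem 9.3], the ring of weak Jacobi forms of weight 0 is a polynomial ring on generators of indices 1, 2 and 3. So
$$\dim J_{0,m-1}=\frac{m^2}{12}+\frac m3+O(1).$$
For $0\le D<4m$, the number of linear conditions defining $J(m,D)$ is
$$K(D)=\sum_{r=1}^{m-1}\Big\lceil\frac{r^2-D}{4m}\Big\rceil=\frac{m^2}{12}-\frac m8-\frac D4+\sum_{r=1}^{m-1}\Big\{\frac{D-r^2}{4m}\Big\}+O(1).$$
The standard bound for Gauss sums gives
$$\sum_{r=1}^{m-1}e\Big(\frac{kr^2}{4m}\Big)=\frac14\sum_{r\bmod4m}e\Big(\frac{kr^2}{4m}\Big)+O(1)\ll\sqrt{m\gcd(k,4m)}.$$
By the Erdős–Turán and Koksma inequalities, the sum of fractional parts therefore differs from $m/2$ by
$$O\Big(1+\sum_{k\le m}k^{-1}\sqrt{m\gcd(k,4m)}\Big)=O_\varepsilon(m^{1/2+\varepsilon}),$$
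uniformly in $D$. Hence
$$K(D)=\frac{m^2}{12}+\frac{3m}8-\frac D4+O_\varepsilon(m^{1/2+\varepsilon}),\tag{9}$$
and
$$\dim J(m,D)\ge\dim J_{0,m-1}-K(D)=\frac14\Big(D-\frac m6\Big)+O_\varepsilon(m^{1/2+\varepsilon}).$$
Since $\varepsilon$ is arbitrary and $J(m,D)$ increases with $D$, this proves (b). It also proves the lower bound in (c). ∎

**Proof of Theorem 1(c).** Fix $0<\varepsilon<1/24$ and put $D_0=m/6-4\varepsilon m$. We claim that
$$\dim J(m,D_0)=o(m).\tag{10}$$
This settles the case $D\le D_0$. For $D>D_0$, (9) and (10) give
$$\dim J(m,D)\le\dim J(m,D_0)+K(D_0)-K(D)=\tfrac14\left(D-\tfrac m6\right)+\varepsilon m+o(m).$$
Letting $\varepsilon\to0$ then proves (c).

We prove (10) by the limit multiplicity method of DeGeorge and Wallach [DW]. Let $\sigma$ be the restriction of $\bar\rho_m$ to $V_m^-$, twisted by the multiplier of $\eta$. It is a unitary representation of $\mathrm{SL}_2(\mathbb Z)$ of dimension $m-1$, with $\sigma(-1)=-1$. Let $\mathcal W$ be the space of holomorphic weight 1 forms for $\sigma$ whose exponents are all at least $\varepsilon$.

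The condition $\chi=0$ has codimension at most 1 in $J(m,D_0)$. On that subspace, $\phi\mapsto\eta h$ is an injection into $\mathcal W$. So it suffices to show that $\dim\mathcal W=o(m)$.

*Traces.* The operators $e_d\mapsto e(bd/2m)\,e_{d+a}$, for $(a,b)\in(\mathbb Z/2m)^2$, form a basis of $\operatorname{End}V_m$. Conjugation by $\rho_m(\gamma)$ permutes them up to unit scalars, through the linear action of $\gamma$ on $(\mathbb Z/2m)^2$. So $|\operatorname{tr}\rho_m(\gamma)|^2$ is at most the number of fixed points of this action. That number is $O_\gamma(m)$ unless $\gamma$ maps to the identity matrix.

The map $e_d\mapsto e_{-d}$ is a scalar multiple of $\rho_m$ evaluated at a lift of $-1$. Projecting to the odd part gives
$$\operatorname{tr}\sigma(\gamma)=O_\gamma(\sqrt m)\qquad(\gamma\ne\pm1).\tag{11}$$

*A pointwise bound.* For $\tau\in\mathbb H$ and $T>0$, let $k_\tau(w)=2i\sqrt y/(w-\bar\tau)$ on the hyperbolic ball of radius $T$ about $\tau$, and let $k_\tau=0$ elsewhere. On the ball,
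$$|k_\tau(w)|^2\operatorname{Im}w=\cosh^{-2}\big(\operatorname{dist}(\tau,w)/2\big).$$
So the squared weight 1 norm of $k_\tau$ on $\mathbb H$ is $C_T=8\pi\log\cosh(T/2)$, which tends to infinity with $T$.

Let $f\in\mathcal W$ and $v\in V_m^-$. The mean value property, applied to $f/k_\tau$, shows that the inner product of $f$ with $k_\tau v$ on $\mathbb H$ is $C_T\sqrt y\,\langle f(\tau),v\rangle$. By unfolding, this equals the inner product on $\mathcal F$ of $f$ with
$$P_{\tau,v}=\sum_{\gamma\in\mathrm{PSL}_2(\mathbb Z)}(k_\tau v)|_{1,\sigma}\gamma.$$
Let $(f_j)$ be an orthonormal basis of $\mathcal W$, and let $v$ run through an orthonormal basis of $V_m^-$. Bessel's inequality, a second unfolding and Cauchy–Schwarz give
$$C_T^2\,y\sum_j|f_j(\tau)|^2\le\sum_v\|P_{\tau,v}\|^2\le C_T\sum_{\substack{\gamma\in\mathrm{PSL}_2(\mathbb Z)\\ \operatorname{dist}(\tau,\gamma\tau)\le2T}}|\operatorname{tr}\sigma(\gamma)|.$$
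As $\tau$ ranges over $\mathcal F\cap\{y\le2\}$, only finitely many $\gamma$ occur, and they do not depend on $m$. On that set, (11) therefore gives
$$y\sum_j|f_j(\tau)|^2\le\frac m{C_T}+O_T(\sqrt m).\tag{12}$$

*Integration.* All exponents of $f_j$ are at least $\varepsilon$. By Parseval, the part of $\|f_j\|^2$ coming from $y>2$ is at most $e^{-4\pi\varepsilon}$ times the part coming from $y>1$. Integrating (12) over $\mathcal F\cap\{y\le2\}$ gives
$$(1-e^{-4\pi\varepsilon})\dim\mathcal W\le\frac\pi3\cdot\frac m{C_T}+O_T(\sqrt m).$$
Divide by $m$, let $m\to\infty$, and then let $T\to\infty$. This proves (10). ∎

**Remark.** We do not determine the optimal constants. Theorem 2 places the optimal pole gap between $1/1200$ and $1/360$. In Theorem 1(a), the number 250 cannot be replaced by 25: for $m=25$ we have $\dim J_{0,24}=61$ and $K(1)=60$, so $J(25,1)\ne0$.
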